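\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\ts}{\tilde s}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{An asymptotic large sieve for quadratic characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For arbitrary coefficients on the odd squarefree $n\in(N/2,N]$, we prove that the mean square in the quadratic large sieve is asymptotic to its diagonal at all but boundedly many dyadic scales $M\ge N^{1+\epsilon}$. We deduce a lower bound of the same order as the upper bound, in a range whose exponent is best possible.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and statement of results}
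A large sieve inequality is an upper bound for a positive Hermitian form built from a family of characters. If the characters were orthogonal, the form would equal its diagonal, so one also asks for a lower bound and for an asymptotic formula. These questions were studied by Ramar\'e \cite{Ra} for Farey fractions, and by Conrey, Iwaniec and Soundararajan \cite{CIS} for primitive Dirichlet characters. Here we consider quadratic characters.

Let $\sumstar$ denote a sum over positive odd squarefree integers. For a nonzero complex sequence $(a_n)$ supported on such integers $n\le N$, put
\[
S(M)=\sumstar_{m\le M}\left|\sumstar_{n\le N}a_n\leg mn\right|^2,\qquad
D=\sumstar_{n\le N}\rho(n)|a_n|^2,
\]
where $\rho(n)=\prod_{p\mid n}p/(p+1)$. The diagonal terms predict that $S(M)$ is close to $\frac4{\pi^2}MD$.

Upper bounds are well understood. After work of Elliott \cite{El} and Jutila \cite{Ju}, Heath-Brown \cite[Theorem 1]{HB} proved that, for all $M,N\ge1$,
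\begin{equation}\label{eqn:HB}
S(M)\ll_\epsilon (MN)^\epsilon(M+N)\sum_n|a_n|^2.
\end{equation}
Jiang, Lau and Tang \cite{JLT} recently removed the factor $(MN)^\epsilon$ when both variables lie in dyadic intervals. They also announce the order of the best constant on initial intervals \cite[Remark 1.4]{JLT}.

Much less is known in the other direction. Estimating the off-diagonal entries of the form in mean square gives the predicted asymptotic for $M\ge N^{2+\epsilon}$. Square root cancellation in every entry, which follows from the Generalized Riemann Hypothesis (GRH), gives the same range. For arbitrary coefficients and $M\le N^{2-\epsilon}$, we know of no earlier result showing even that $S(M)\ne0$.

To state our results, let $D_j$ be the part of $D$ with $2^j\le n<2^{j+1}$, and put $D_*=(\sum_jD_j^{1/2})^2$. Then $D_*\ge D$, and $D_*\le2D$ if $(a_n)$ is supported on $(N/2,N]$.

\begin{thm}\label{thm:asymp}
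Let $\epsilon,\delta>0$. For every $N\ge1$ and every sequence $(a_n)$ as above, the inequality
\[
\left|S(M)-\frac4{\pi^2}MD\right|\le\delta MD
\]
holds for all $M\ge N^{1+\epsilon}$ outside $O_{\epsilon,\delta}(D_*/D)$ intervals of the form $[2^j,2^{j+1})$.
\end{thm}

On a dyadic range of $n$, the number of exceptional intervals is thus bounded independently of $N$ and of the coefficients. This leads to a two-sided large sieve with no exceptions.

\begin{thm}\label{thm:lower}
For every $\epsilon>0$ there is a constant $C_\epsilon$ such that, whenever $(a_n)$ is supported on $(N/2,N]$ and $M\ge C_\epsilon N^{1+\epsilon}$,
\[
\sumstar_{m\le M}\left|\sumstar_{N/2<n\le N}a_n\leg mn\right|^2
\asymp_\epsilon M\sumstar_{N/2<n\le N}\rho(n)|a_n|^2.
\]
\end{thm}

In particular, the characters $\leg\cdot n$ with $N/2<n\le N$ are linearly independent on the integers up to $C_\epsilon N^{1+\epsilon}$. The exponent $1$ cannot be lowered: for $M\le N/3$ and $N$ large, there are fewer values of $m$ than of $n$.

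Theorem \ref{thm:asymp} also applies to the usual sequences on an initial interval, such as $\mu(n)$ or the indicator function of the primes, since these have $D_*\ll D$. For $\mu(n)$, Gao and Zhao \cite{GZ} obtained a smoothed asymptotic for all $M\ge N^{1+\epsilon}$ on GRH. Our formula is unconditional, at the price of the exceptional intervals. For completely arbitrary coefficients on $[1,N]$, the ratio $D_*/D$ may have order $\log N$, and we claim no lower bound in that generality.

\subsection{Rough concept}
This subsection is only heuristic. Suppose that $n\asymp N$. After opening the square and applying the functional equation in $m$, the difference between $S(M)/M$ and its diagonal resembles
\begin{equation}\label{eqn:sketch}
\frac1N\sumstar_{k\asymp N^2/M}\left|\sumstar_n a_n\leg kn\right|^2.
\end{equation}
This is as large as $D$ when $a_n$ is one of the characters $\leg kn$, so it cannot be discarded for any given $M$. However, different dyadic values of $M$ involve different values of $k$. A large sieve for all $k\le N^{1-\epsilon}$ together, with no loss, bounds the \emph{sum} of \eqref{eqn:sketch} over dyadic $M$ by $O(D)$. Hence only boundedly many scales can be bad. There are only $O(\log N)$ scales below $N^2$, so even a loss of $\log N$ would be fatal.

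The expression \eqref{eqn:sketch} ignores common factors of the two values of $n$. These produce characters multiplied by pseudo-characters in the sense of Selberg \cite{Se}; related functions occur in \cite[Lemma 2.3]{JLT}. We therefore work with a larger family $\chi_\alpha$, which at each prime is a complete orthonormal system of four functions. In this basis the local functional equation is, up to normalization, a unitary matrix on the line $\operatorname{Re}w=1$. So nothing is lost in the product over primes. The dual sum is controlled by the same family with shorter variables, and we can argue by induction.

Descent through the dual sum goes back to Heath-Brown \cite{HB}. For Hecke eigenvalues, Li \cite{Li} carried out such a descent with no logarithmic loss, extracting a reciprocal zeta factor from the dual Euler product as we do. The device of building Riemann's $\xi$-function into the weight appears in \cite[\S3]{JLT}. The only large sieve inequality that we assume is \eqref{eqn:HB}.

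\section{Preliminary results}\label{sec:prelim}
From now on $p$ and $q$ are odd primes, $v_p$ is the $p$-adic valuation, $\tau$ is the divisor function, and $w=\sigma+it$. By duality, \eqref{eqn:HB} holds equally with $\leg nm$ in place of $\leg mn$. We also need Gallagher's inequality \cite[Theorem 1]{Ga}: for any finite sum,
\begin{equation}\label{eqn:Gallagher}
\int_{-1}^1\Big|\sum_n b_nn^{-it}\Big|^2dt\ll
\int_0^\infty\Big|\sum_{u<n\le eu}b_n\Big|^2\frac{du}u.
\end{equation}

For odd positive integers $u,v$, define
\[
[u,v]=\prod_{p\ne q}\leg qp^{v_q(u)v_p(v)}.
\]
This symbol is $\pm1$, is completely multiplicative in each variable, and equals $\leg uv$ when $(u,v)=1$. Quadratic reciprocity gives
\begin{equation}\label{eqn:recip}
[u,v][v,u]=(-1)^{(u-1)(v-1)/4}\prod_{p\equiv3\bmod4}(-1)^{v_p(u)v_p(v)}.
\end{equation}

For each $p$, put $\lambda=(1+1/p)^{1/2}$ and define four functions on $\{0,1\}$ by
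\[
\begin{array}{c|cccc}
v&f_0(v)&f_1(v)&f_2(v)&f_3(v)\\ \hline
0&1&\lambda&p^{-1/2}&0\\
1&1&0&-p^{1/2}&\lambda p^{1/2}.
\end{array}
\]
We suppress their dependence on $p$. For $i\equiv j\bmod2$ they satisfy
\begin{equation}\label{eqn:orth}
f_i(0)f_j(0)+p^{-1}f_i(1)f_j(1)=\lambda^2\,1_{i=j}.
\end{equation}
Let $\cA$ be the set of odd positive integers not divisible by the fourth power of a prime. For $\alpha\in\cA$ and odd squarefree $m$, put
\[
\chi_\alpha(m)=[m,\alpha]\prod_pf_{v_p(\alpha)}(v_p(m)).
\]
If $n$ is odd and squarefree, then
\begin{equation}\label{eqn:chin}
\chi_n(m)=\rho(n)^{-1/2}\leg mn.
\end{equation}

Our first Lemma extends \eqref{eqn:HB} to this family. In it we write $\alpha=k_1k_2^2k_3^3$ with $k_1k_2k_3$ squarefree, and set $\mathfrak q(\alpha)=k_1k_2k_3^2\le\alpha$.

\begin{lem}\label{lem:crude}
For $X,Y,Q\ge1$ and $\eta>0$,
\[
\sum_{\substack{\mathfrak q(\alpha)\le Y\\ k_1\le Q}}
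\Big|\sumstar_{n\le X}b_n\chi_\alpha(n)\Big|^2
\ll_\eta(XY)^\eta\big(X+\min(Y,XQ)\big)\sum_n|b_n|^2.
\]
\end{lem}
\begin{proof}
Since $f_2(v_p(n))=p^{-1/2}(1-(p+1)1_{p\mid n})$, we have
\[
\chi_\alpha(n)=\leg n{k_1}[n,k_3]\left(\frac{k_3}{k_2\,\rho(k_1k_3)}\right)^{1/2}
\sum_{d\mid k_2}\frac{\mu(d)d}{\rho(d)}1_{dk_3\mid n}.
\]
Apply Cauchy--Schwarz in $d$, and sum over $k_2/d\le Y$. The left side of the Lemma is then
\[
\ll Y^{\eta/2}\sum_{dk_3\le X}dk_3\sumstar_{k_1\le\min(Y/(dk_3),Q)}
\Big|\sumstar_{\substack{n\le X\\ dk_3\mid n}}b_n[n,k_3]\leg{n/(dk_3)}{k_1}\Big|^2.
\]
The claim follows from \eqref{eqn:HB} and the divisor bound.
\end{proof}

Next we fix the weight
\[
W(u)=\sum_{j\ge1}\pi j^2u\,(2\pi j^2u-3)e^{-\pi j^2u}.
\]
Its Mellin transform is $\xi(2w)=(2w-1)\pi^{-w}\Gamma(w+1)\zeta(2w)$. The functional equation of $\xi$ gives $W(u)=u^{-1/2}W(1/u)$. Every term is positive for $u\ge1$, so $W>0$ everywhere. Moreover, $W$ and its derivatives decay faster than any power at $0$ and at $\infty$.

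Opening a mean square will lead to the Dirichlet series
\[
Z_{\alpha,\beta}(w)=\sumstar_m\frac{\chi_\alpha(m)\chi_\beta(m)}{m^w}.
\]
To write its functional equation, put $x=p^{-w}$ and $y=p^{w-1}$, so that $xy=1/p$. Let
\[
\vartheta=1-x^2,\quad A=1-\frac1p,\quad B=y-x,\quad C=p^{1/2}x-p^{-1/2}y,
\]
and $F^v_{ij}=f_i(v)f_j(v)$. Define symmetric matrices $\Theta^0,\Theta^1$, indexed by $0\le i,j\le3$, by
\begin{equation}\label{eqn:Theta}
(\vartheta\Theta^0_{ij},\ \vartheta\Theta^1_{ij})=
\begin{cases}
(AF^0_{ij}+xBF^1_{ij},\ BF^0_{ij}+xAF^1_{ij})&\text{if }i\equiv j\bmod2,\\
(CF^0_{ij},\ xCF^1_{ij})&\text{otherwise}.
\end{cases}
\end{equation}
In particular $\Theta^0_{00}=1$ and $\Theta^1_{00}=y$. Let $\zeta_o$ be $\zeta$ with its Euler factor at $2$ removed. For odd $l$, let $\mathfrak a=0$ or $1$ according as $l\equiv1$ or $3\bmod4$, and put
\[
H_l(w)=\frac{(2w-1)\Gamma(w+1)}{\sqrt\pi}\,
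\frac{\Gamma(\frac{1-w+\mathfrak a}2)}{\Gamma(\frac{w+\mathfrak a}2)}\,
\frac{1+\leg2l2^{w-1}}{1+\leg2l2^{-w}}\,
\frac{\zeta(2-2w)}{\zeta_o(3-2w)}.
\]
This depends only on $l\bmod8$. It is holomorphic for $0<\sigma\le1$, because $2w-1$ cancels the pole at $1/2$ and $1/\zeta_o(3-2w)$ cancels the possible pole at $1$. Stirling's formula and the classical bound $1/\zeta(s)\ll\log(2+|\operatorname{Im}s|)$ for $\operatorname{Re}s\ge1$ give
\begin{equation}\label{eqn:Hbdd}
H_l(w)\ll_\eta e^{-|t|}\qquad(\eta\le\sigma\le1).
\end{equation}

\begin{lem}\label{lem:Z}
Let $\alpha,\beta\in\cA$. The function $\xi(2w)Z_{\alpha,\beta}(w)$ is holomorphic for $\sigma>0$, apart from at most a simple pole at $w=1$ with residue $\frac2{3\pi}1_{\alpha=\beta}$. It decays exponentially in closed vertical strips in this region, and equals
\begin{equation}\label{eqn:FE}
H_{\alpha\beta}(w)\,\zeta_o(3-2w)\,Z^*(w)
\prod_{p\mid\alpha\beta}\big(\Theta^0_{ij}+[p,\alpha\beta]\Theta^1_{ij}\big).
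\end{equation}
Here $i=v_p(\alpha)$, $j=v_p(\beta)$, and $Z^*$ is the continuation from $\sigma<0$ of
\[
Z^*(w)=\sumstar_{(k,\alpha\beta)=1}\leg k{\alpha\beta}k^{w-1}.
\]
\end{lem}
\begin{proof}
Put $\varepsilon_p=[p,\alpha\beta]$. Then $Z_{\alpha,\beta}=\prod_pF_p$, where $F_p=F^0_{ij}+\varepsilon_pxF^1_{ij}$. Let $\ell$ be the squarefree part of $\alpha\beta$ and let $\chi=\leg\cdot\ell$, so that $\varepsilon_p=\chi(p)$ for $p\nmid\ell$. Comparing Euler factors,
\[
\zeta(2w)Z_{\alpha,\beta}(w)=\frac{L(w,\chi)}{1+\chi(2)2^{-w}}
\prod_{p\mid\alpha\beta}F_p\,\frac{1-\chi(p)x}{1-x^2}.
\]
This gives the continuation and the decay. A pole requires $\ell=1$, and then \eqref{eqn:orth} shows that $Z_{\alpha,\beta}$ has residue $\frac4{\pi^2}1_{\alpha=\beta}$. Also $\xi(2)=\pi/6$.

Now apply the functional equation of $L(w,\chi)$, whose root number is $1$, and write
\[
L(1-w,\chi)=\zeta(2-2w)Z^*(w)(1+\chi(2)2^{w-1})
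\prod_{p\mid\alpha\beta}\frac{1-y^2}{1-\chi(p)y}.
\]
Distribute the factor $\ell^{1/2-w}$ among the primes dividing $\ell$. Then $F_p$ is multiplied by
\[
\frac{1+\varepsilon_py}{1+\varepsilon_px}=\frac{A+\varepsilon_pB}\vartheta\quad(p\nmid\ell),
\qquad p^{1/2}x\,\frac{1-y^2}{1-x^2}=\frac C\vartheta\quad(p\mid\ell).
\]
Since $\ell\equiv\alpha\beta\bmod8$, this gives \eqref{eqn:FE}.
\end{proof}

\section{Main Propositions}\label{sec:prop}
Let $\Delta(X,K)$ be the least non-negative constant such that
\[
\sumstar_{m\le X}\Big|\sum_{\substack{\alpha\in\cA\\ \alpha\le K}}c_\alpha\chi_\alpha(m)\Big|^2
\le\Delta(X,K)\|c\|^2
\]
for all $(c_\alpha)$, where $\|\cdot\|$ is the $\ell^2$ norm. By duality, the transposed inequality has the same constant. For $G,K\ge1$, put
\[
\Delta_G(K)=\sup_{1\le X\le2K}\frac{\Delta(X,X/G)}X.
\]
For $(c_\alpha)$ supported on $\cA\cap[1,K]$, let $\|c\|_*$ be the sum of its $\ell^2$ norms on the intervals $[2^j,2^{j+1})$, and let
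\[
\cS(M)=\sumstar_mW\left(\frac mM\right)\Big|\sum_\alpha c_\alpha\chi_\alpha(m)\Big|^2.
\]
The following summation formula is the key step.

\begin{prop}\label{prop:key}
Let $G,K\ge1$ and let $(c_\alpha)$ be as above. There is a function $\Phi$ on $\mathbb R$, independent of $M$, such that for all $M\ge\max(2,GK)$ and $\eta>0$,
\[
\frac{\cS(M)}M=\frac2{3\pi}\|c\|^2+\int_{-\infty}^\infty\Phi(t)M^{it}\,dt
+O_\eta\left(M^\eta\left(\frac{GK}M\right)^{1/4}\|c\|^2\right).
\]
Moreover, with absolute implied constants,
\begin{equation}\label{eqn:Phibdd}
\int_{-\infty}^\infty|\Phi(t)|\,dt\ll\Delta_G(K)\|c\|^2,\qquad
\sup_t|\Phi(t)|\ll\Delta_G(K)\|c\|_*^2.
\end{equation}
\end{prop}

Iterating it gives a large sieve without loss for the enlarged family.

\begin{prop}\label{prop:sieve}
For every $0\le\theta<1$ and $X\ge1$ we have $\Delta(X,X^\theta)\ll_\theta X$.
\end{prop}

\subsection{Notation}
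In \S\ref{sec:keyproof} we fix $0<\eta\le1/100$. Implied constants may depend on $\eta$, except on the line $\sigma=1$ and in exponents written $O(\eta)$, where they are absolute.

\subsection{Outline}
We prove Proposition \ref{prop:key} in \S\ref{sec:keyproof} and Proposition \ref{prop:sieve} in \S\ref{sec:sieveproof}. The two Theorems are deduced in \S\ref{sec:thmproof}.

\section{Proof of Proposition \ref{prop:key}}\label{sec:keyproof}
\subsection{The local matrices}
We first express $\Theta^e$ in a new basis. For $e\in\{0,1\}$, define functions on $\{0,1,2,3\}$ by
\begin{align*}
g_{e,0}&=(f_e(0),f_e(1),0,0),& g_{e,2}&=(0,0,\lambda p,0),\\
g_{e,1}&=(f_{e+2}(0),f_{e+2}(1),0,0),& g_{e,3}&=(0,0,0,\lambda p^{3/2}).
\end{align*}
The matrix $O^e=(\lambda^{-1}p^{-i/2}g_{e,h}(i))_{i,h}$ is symmetric and orthogonal. Indeed,
\[
O^0=\frac1\lambda\begin{pmatrix}1&p^{-1/2}\\p^{-1/2}&-1\end{pmatrix}\oplus I_2,\qquad O^1=I_4.
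\]
Put $z=y^2$, $\vartheta_0=1$, and $\vartheta_i=\vartheta$ for $i\ge1$. Define
\[
P^e_{ij}=y^{i+j}\vartheta_i\vartheta_j\Theta^e_{ij},\qquad
T^e=\frac{O^eP^eO^e}{\lambda^2(1-z/p)}.
\]
Equivalently,
\begin{equation}\label{eqn:basis}
\frac{\Theta^e_{ij}}{1-p^{2w-3}}
=\frac{p^{(i+j)(1/2-w)}}{\vartheta_i\vartheta_j}
\sum_{h,h'}g_{e,h}(i)\,T^e_{hh'}\,g_{e,h'}(j).
\end{equation}

We attach two exponents to each pair $(e,h)$:
\[
\begin{array}{c|cccc|cccc}
(e,h)&(0,0)&(0,1)&(0,2)&(0,3)&(1,0)&(1,1)&(1,2)&(1,3)\\ \hline
s&0&2&2&3&1&3&3&4\\
\ts&0&1&2&3&1&2&2&3.
\end{array}
\]
A \emph{label} $\omega$ is a choice of $(e_p,h_p)$ for every $p$, equal to $(0,0)$ for all but finitely many $p$. We set
\[
k(\omega)=\prod_pp^{e_p},\qquad s(\omega)=\prod_pp^{s(e_p,h_p)},\qquad
\ts(\omega)=\prod_pp^{\ts(e_p,h_p)}.
\]
Note that $k(\omega)\le\ts(\omega)\le s(\omega)$. Further, let
\[
g_\omega(\alpha)=[k(\omega),\alpha]\prod_pg_{e_p,h_p}(v_p(\alpha)),\qquad
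T_{\omega\omega'}(w)=1_{k(\omega)=k(\omega')}\prod_pT^{e_p}_{h_ph_p'}.
\]

\begin{lem}\label{lem:T}
The product defining $T_{\omega\omega'}(w)$ converges uniformly for $0\le\sigma\le1$. For finitely supported functions $U,V$ on labels,
\[
\sum_{\omega,\omega'}U_\omega T_{\omega\omega'}(w)V_{\omega'}\ll
\begin{cases}
\|U\|\,\|V\|&\text{if }\sigma=1,\\
\|s^{\eta-1/4}U\|\,\|V\|&\text{if }\sigma=3/4,\\
\|\ts^{\eta-1/2}U\|\,\|V\|&\text{if }\sigma=1/2,\\
\|\ts^{\eta-1/2}U\|\,\|\ts^{\eta-1/2}V\|&\text{if }\sigma=\eta.
\end{cases}
\]
\end{lem}
\begin{proof}
Substituting $xy=1/p$ in \eqref{eqn:Theta}, the nonzero entries with $i\le j$ are
\begin{align*}
P^0_{00}&=1,&P^1_{00}&=y,\\
P^0_{01}&=\lambda p^{-1/2}(1-z),&P^1_{02}&=-p^{-1/2}y(1-z),\\
P^0_{02}&=p^{-3/2}(1-z),&P^1_{03}&=\lambda p^{-1}y(1-z),\\
P^0_{11}&=(1-p^{-2})(z-p^{-2}),&P^1_{11}&=\vartheta\lambda^2y(z-p^{-1}),\\
P^0_{12}&=\vartheta\lambda p^{-1}z(1-z),&P^1_{22}&=\vartheta yz(1-p^{-1}-p^{-2}+zp^{-1}),\\
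P^0_{22}&=\vartheta z\big((1+p^{-1}-p^{-2})z-p^{-1}\big),&P^1_{23}&=-\vartheta\lambda p^{-1/2}yz(1-z),\\
P^0_{33}&=\vartheta\lambda^2z^2(z-p^{-1}),&P^1_{33}&=\vartheta(1-p^{-2})yz^2.
\end{align*}
For $0\le\sigma\le1$ we have $1/p\le|y|\le1$ and $|\vartheta|\le2$. The entries of $\lambda^2O^0P^0O^0$ in positions $00$, $01$ and $11$ are respectively
\[
1+\frac{2-z}p+O(p^{-2}),\qquad O(p^{-3/2}),\qquad z+O(p^{-1}).
\]
It follows that
\begin{equation}\label{eqn:T0}
\begin{gathered}
T^0_{00}=1+O(p^{-2}),\qquad T^0_{01},\,T^0_{02}\ll p^{-3/2},\qquad T^0_{11}\ll|y|^2+p^{-1},\\
T^0_{12}\ll|y|p^{-1},\qquad T^0_{22}\ll|y|^3,\qquad T^0_{33}\ll|y|^5,
\end{gathered}
\end{equation}
and
\begin{equation}\label{eqn:T1}
\begin{gathered}
T^1_{00}\ll|y|,\qquad T^1_{02}\ll|y|p^{-1/2},\qquad T^1_{03}\ll|y|p^{-1},\\
T^1_{11}\ll|y|^3+|y|p^{-1},\quad T^1_{22}\ll|y|^3,\quad
T^1_{23}\ll|y|^3p^{-1/2},\quad T^1_{33}\ll|y|^5.
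\end{gathered}
\end{equation}
The other entries with $h\le h'$ vanish. This proves the convergence.

The matrix $(T_{\omega\omega'})$ is block diagonal with respect to $k(\omega)$. Each finite part of a block is a submatrix of a finite tensor product of local matrices, times a bounded scalar. So in each of the four cases it suffices to show that the local matrices, with the corresponding weights inserted, have norm at most $1+O(p^{-1-\eta})$.

First let $\sigma=1$. By \eqref{eqn:orth}, the $4\times4$ matrix with entry $\lambda^{-1}p^{-v/2}f_i(v)1_{i\equiv b\bmod2}$ in row $(v,b)\in\{0,1\}^2$ and column $i$ is orthogonal. By \eqref{eqn:Theta}, it conjugates $\vartheta\lambda^{-2}\Theta^0$ and $\vartheta\lambda^{-2}\Theta^1$ into
\[
R\oplus pxBI_2\quad\text{and}\quad BI_2\oplus pxR,\qquad\text{where }
R=\begin{pmatrix}A&C\\C&A\end{pmatrix}.
\]
Here $|y|=1$ and $px=\bar y$. Thus $C$ is purely imaginary, and
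\[
|A\pm C|^2=\Big(1-\frac1p\Big)^2+\frac{4\sin^2(t\log p)}p=|B|^2=\Big|1-\frac zp\Big|^2.
\]
Both matrices are therefore $|1-z/p|$ times a unitary matrix. Since $\vartheta=1+O(p^{-2})$, we obtain $\|T^e\|\le1+O(p^{-2})$.

For the other three cases, \eqref{eqn:T0} and \eqref{eqn:T1} with $|y|=p^{\sigma-1}$ give
\[
T^e_{hh'}\ll
\begin{cases}
p^{-s(e,h)/4}&(\sigma=3/4),\\
p^{-\ts(e,h)/2}&(\sigma=1/2),\\
p^{-(1-\eta)(\ts(e,h)+\ts(e,h'))/2}&(\sigma=\eta).
\end{cases}
\]
Multiply this entry by $p^{(1/4-\eta)s(e,h)}$, by $p^{(1/2-\eta)\ts(e,h)}$, or by $p^{(1/2-\eta)(\ts(e,h)+\ts(e,h'))}$ respectively. For $e=1$ every weighted entry is $O(p^{-\eta})$, so the norm is at most $1$ for large $p$. For $e=0$ the corner entry is $1+O(p^{-2})$, the rest of the first row and column is $O(p^{-1/2-\eta})$, and all other entries are $O(p^{-\eta})$. For large $p$ the norm is therefore at most that of
\[
\begin{pmatrix}1+O(p^{-2})&O(p^{-1/2-\eta})\\O(p^{-1/2-\eta})&1/2\end{pmatrix},
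\]
which is $1+O(p^{-1-\eta})$. For the finitely many remaining primes the norms are bounded.
\end{proof}

\subsection{Sums over labels}
We now relate the functions $g_\omega$ to the family $\chi_\alpha$. Put
\[
\tau_0=2\max_{r\le K}\tau(r),\qquad L=G\tau_0^2\ll GK^\eta.
\]

\begin{lem}\label{lem:mass}
Let $1\le K_1\le K$, and let $(b_\alpha)$ be supported on the $\alpha\in\cA$ with $K_1\le\alpha<2K_1$ and $\alpha\le K$. For $Y,Q\ge1$,
\begin{align}
\sum_{\substack{\ts(\omega)\le Y\\k(\omega)\le Q}}\Big|\sum_\alpha b_\alpha g_\omega(\alpha)\Big|^2
&\ll(K_1Y)^\eta\big(K_1+\min(Y,K_1Q)\big)\|b\|^2,\label{eqn:masscrude}\\
\sum_{s(\omega)\le K_1/L}\Big|\sum_\alpha b_\alpha g_\omega(\alpha)\Big|^2
&\ll\Delta_G(K)K_1\|b\|^2.\label{eqn:masssharp}
\end{align}
The implied constant in \eqref{eqn:masssharp} is absolute.
\end{lem}
\begin{proof}
We may assume that $b$ is supported on one class modulo $4$. A label $\omega$ is determined by
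\[
r=\prod_{h_p\ge2}p^{h_p},\qquad k_0=\prod_{h_p\ge2}p^{e_p},\qquad
\nu=\prod_{h_p\le1}p^{e_p+2h_p}.
\]
Here $\nu\in\cA$ is coprime to $r$, and we have $s(\omega)=rk_0\nu$ and $\ts(\omega)=r\,\mathfrak q(\nu)$.

The value $g_\omega(\alpha)$ vanishes unless $\alpha=rn$ with $n$ squarefree and coprime to $r$. In that case $r$ is the squarefull part of $\alpha$, and
\begin{equation}\label{eqn:gchi}
g_\omega(rn)=\pm\left(\frac r{\rho(r)}\right)^{1/2}[n,k_0]\,\chi_\nu(n),
\end{equation}
with a sign independent of $n$. To check the sign, note that $[k(\omega),n]=[k_0\nu,n]$ and apply \eqref{eqn:recip}. The class of $n$ modulo $4$ is fixed. When $\chi_\nu(n)\ne0$, the primes with $v_p(n)v_p(k_0\nu)$ odd are exactly those with $v_p(\nu)=3$.

Different values of $r$ involve disjoint sets of $\alpha$, so it suffices to treat one $r$, with $r\le K$ and $r<2K_1$. Put $X=2K_1/r$. For each of the at most $\tau(r)$ values of $k_0$, absorb $[n,k_0]$ into the coefficients and apply Lemma \ref{lem:crude} with $Y/r$ in place of $Y$. This proves \eqref{eqn:masscrude}.

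For \eqref{eqn:masssharp}, let $r_0$ be the product of the primes dividing $r$ but not $k_0$. If $d\mid r_0$ and $(n,r)=1$, then
\[
\chi_{\nu k_0d^2}(n)=(d\rho(k_0))^{-1/2}[n,k_0]\,\chi_\nu(n).
\]
Now $\sum_{d\mid r_0}1/d=1/\rho(r_0)\ge1$, and the terms with $d>\tau_0$ contribute at most $1/2$. Hence \eqref{eqn:gchi} gives
\[
\Big|\sum_\alpha b_\alpha g_\omega(\alpha)\Big|^2\le
2r\sum_{\substack{d\mid r_0\\d\le\tau_0}}
\Big|\sumstar_{\substack{n\le X\\(n,r)=1}}b_{rn}\chi_{\nu k_0d^2}(n)\Big|^2.
\]
For fixed $r$ the integers $\nu k_0d^2$ are distinct elements of $\cA$. They are at most $\tau_0^2K_1/(Lr)\le X/G$. Summing over $\omega$, we obtain \eqref{eqn:masssharp} from $r\Delta(X,X/G)\le2K_1\Delta_G(K)$.
\end{proof}

\subsection{The dual sum}
By Mellin inversion and Lemma \ref{lem:Z},
\[
\cS(M)=\frac2{3\pi}M\|c\|^2+\sum_{\alpha,\beta}c_\alpha\overline{c_\beta}\,
\frac1{2\pi i}\int_{(\eta)}\xi(2w)Z_{\alpha,\beta}(w)M^w\,dw.
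\]
Insert \eqref{eqn:FE}, and expand the finite product as a sum over squarefree $k_1\mid\alpha\beta$. Put $Q=M^{100}$. In the term indexed by $k_1$, replace $Z^*(w)$ by its partial sum up to $Q/k_1$. We claim that the total error is $O(M^{O(\eta)}K\|c\|^2)$.

Suppose first that $\alpha\beta$ is not a square. Detecting the squarefree condition by M\"obius inversion, the coefficients of $Z^*$ have partial sums $O(\alpha\beta\sqrt u)$ up to $u$. So the series converges on $\sigma=\eta$, with tail $O((1+|t|)K^2(Q/K^2)^{\eta-1/2})$. By \eqref{eqn:Theta} we have $\Theta^e_{ij}\ll p^{(i+j)/2}$ on this line. As $K\le M$, these pairs contribute $O(\|c\|^2)$.

If $\alpha\beta$ is a square, write $\alpha=kd_1^2$ and $\beta=kd_2^2$ with $k$ squarefree. Both $Z^*(w)$ and its partial sum are $O((1+|t|)M^{O(\eta)})$. For $i\equiv j\bmod2$ we have $\Theta^e_{ij}\ll p^{(\lfloor i/2\rfloor+\lfloor j/2\rfloor)/2}$. So these pairs contribute
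\[
\ll M^{O(\eta)}\sum_k\Big(\sum_{d\le\sqrt K}d^{1/2}|c_{kd^2}|\Big)^2
\ll M^{O(\eta)}K\|c\|^2,
\]
which proves the claim.

Since $\Theta^0_{00}=1$ and $\Theta^1_{00}=y$, the truncated form of \eqref{eqn:FE} is
\[
H_{\alpha\beta}(w)\zeta_o(3-2w)\sumstar_{k\le Q}[k,\alpha\beta]
\prod_p\Theta^{v_p(k)}_{v_p(\alpha),v_p(\beta)}.
\]
Put $E_w(\alpha)=\prod_{p\mid\alpha}(1-p^{-2w})^{-1}$. By \eqref{eqn:basis}, the last expression equals
\[
H_{\alpha\beta}(w)E_w(\alpha)E_w(\beta)(\alpha\beta)^{1/2-w}
\sum_{k(\omega),\,k(\omega')\le Q}g_\omega(\alpha)T_{\omega\omega'}(w)g_{\omega'}(\beta).
\]
This series converges absolutely and uniformly for $\eta\le\sigma\le3/4$. Indeed, at a prime $p\nmid k\alpha\beta$ the sum of the absolute values of the local terms is $1+O(p^{-3/2})$, by \eqref{eqn:T0}.

Split $\alpha$ and $\beta$ into classes modulo $8$, and into intervals $[K_1,2K_1)$ and $[K_2,2K_2)$ with $K_1,K_2\le K$ powers of $2$. For each choice, put
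\begin{align*}
U_\omega(w)&=\sum_\alpha c_\alpha E_w(\alpha)\alpha^{1/2-w}g_\omega(\alpha),\\
V_{\omega'}(w)&=\sum_\beta\overline{c_\beta}E_w(\beta)\beta^{1/2-w}g_{\omega'}(\beta).
\end{align*}
Up to the error above, $\cS(M)-\frac2{3\pi}M\|c\|^2$ is a sum of $O(\log^22K)$ integrals
\begin{equation}\label{eqn:block}
\frac1{2\pi i}\int_{(\eta)}H_l(w)M^w
\sum_{k(\omega),\,k(\omega')\le Q}U_\omega(w)T_{\omega\omega'}(w)V_{\omega'}(w)\,dw.
\end{equation}

\subsection{The contribution of large labels}
Call the pair $(\omega,\omega')$ \emph{small} if $s(\omega)\le K_1/L$ and $s(\omega')\le K_2/L$. We show that all other pairs go into the error term.

Let $\eta\le\sigma\le3/4$, so that $E_w(\alpha)\ll\alpha^\eta$, and restrict throughout to $k(\omega)\le Q$. By \eqref{eqn:masscrude},
\begin{equation}\label{eqn:Unorms}
\begin{aligned}
\|U1_{\ts\le K_1}\|&\ll M^{O(\eta)}K_1^{1-\sigma}\|c\|,\\
\|\ts^{\eta-1/2}U1_{\ts>K_1}\|&\ll M^{O(\eta)}K_1^{1/2-\sigma}\|c\|.
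\end{aligned}
\end{equation}
For the second bound we sum over dyadic $Y\ge K_1$, and use
\[
\sum_YY^{3\eta-1}\min(Y,K_1Q)\ll(K_1Q)^{3\eta}.
\]
The same bounds hold for $V$, with $K_2$ in place of $K_1$.

The pairs that are not small form five product sets. Since $T$ is symmetric, there are three cases to consider. In each we move the contour for that part of \eqref{eqn:block}, and apply Lemma \ref{lem:T}, \eqref{eqn:Hbdd} and \eqref{eqn:Unorms}. We omit a factor $M^{O(\eta)}\|c\|^2$ from each bound.
\begin{enumerate}
\item If $\ts(\omega)\le K_1$, $\ts(\omega')\le K_2$ and $s(\omega)>K_1/L$, take $\sigma=3/4$. The contribution is
\[
\ll M^{3/4}(L/K_1)^{1/4}(K_1K_2)^{1/4}\le M(LK/M)^{1/4}.
\]
\item If $\ts(\omega)>K_1$ and $\ts(\omega')\le K_2$, take $\sigma=1/2$. The contribution is $\ll(MK_2)^{1/2}$.
\item If $\ts(\omega)>K_1$ and $\ts(\omega')>K_2$, keep $\sigma=\eta$. The contribution is $\ll(K_1K_2)^{1/2}$.
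\end{enumerate}
Hence all errors so far total $O(M^{1+O(\eta)}(GK/M)^{1/4}\|c\|^2)$. After rescaling $\eta$, this is the error term of the Proposition.

\subsection{The contribution of small labels}
There are finitely many small pairs, and for them the conditions $k(\omega),k(\omega')\le Q$ hold automatically. Move the contour to $\sigma=1$ and sum over $K_1,K_2$ and the classes modulo $8$. The result is $M\int\Phi(t)M^{it}\,dt$, where $\Phi$ does not depend on $M$.

By Lemma \ref{lem:T} and \eqref{eqn:Hbdd}, $|\Phi(t)|$ is bounded by a constant times a sum of $O(1)$ expressions $e^{-|t|}\|\mathcal U(t)\|^2$, where
\[
\mathcal U_\omega(t)=\sum_{K_1\ge Ls(\omega)}\ \sum_{K_1\le\alpha<2K_1}
b_\alpha E_{1+it}(\alpha)\alpha^{-1/2-it}g_\omega(\alpha).
\]
Here $K_1$ runs over powers of $2$, and $b$ is the restriction of $c$ or $\bar c$ to a class modulo $8$. Since $E_{1+it}(\alpha)\ll1$, the triangle inequality and \eqref{eqn:masssharp} give $\|\mathcal U(t)\|^2\ll\Delta_G(K)\|c\|_*^2$. This is the second bound in \eqref{eqn:Phibdd}.

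For the first bound, it suffices to show that for every real $t_0$,
\begin{equation}\label{eqn:unit}
\int_{t_0-1}^{t_0+1}\|\mathcal U(t)\|^2\,dt\ll\Delta_G(K)\|b\|^2.
\end{equation}
We have $E_{1+it}(\alpha)=\sum_dd^{-2-2it}$, summed over those $d$ whose prime factors all divide $\alpha$. By Minkowski's inequality we may fix $d$, and absorb the condition on $\alpha$ and the factor $\alpha^{-it_0}$ into $b_\alpha$. Now apply \eqref{eqn:Gallagher} for each $\omega$. An interval $(u,eu]$ meets at most three of the intervals $[K_1,2K_1)$. So \eqref{eqn:masssharp} bounds the sum over $\omega$ by
\[
\ll\Delta_G(K)\int_0^\infty\sum_{u<\alpha\le eu}|b_\alpha|^2\,\frac{du}u
=\Delta_G(K)\|b\|^2.
\]
This proves \eqref{eqn:unit}, and with it Proposition \ref{prop:key}.

\section{Proof of Proposition \ref{prop:sieve}}\label{sec:sieveproof}
The case $\theta=0$ is trivial, since $\chi_1=1$. We show that if the Proposition holds for some $\theta'\in[0,1)$, then it holds for every $0\le\theta<1/(2-\theta')$. The supremum $\theta_0$ of the admissible exponents then satisfies $\theta_0\ge1/(2-\theta_0)$, which forces $\theta_0=1$.

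Put $\delta=1-\theta(2-\theta')>0$, and let $X$ be large. Take
\[
K=X^\theta,\qquad G=(2K)^{1-\theta'}.
\]
For $1\le X'\le2K$ we have $X'/G\le(X')^{\theta'}$, so $\Delta_G(K)\ll1$ by hypothesis. Also $GK\le2X^{1-\delta}$. Proposition \ref{prop:key} with $\eta=\delta/8$ now gives
\[
\cS(M)\ll M\|c\|^2\qquad(X^{1-\delta/2}\le M\le X).
\]
The weight $W$ is positive, and is bounded below on $[1/2,1]$. Summing over $M=X/2^j$, we see that the integers $X^{1-\delta/2}<m\le X$ contribute $O(X)$ to $\Delta(X,K)$. By Lemma \ref{lem:crude} and duality, the remaining $m$ contribute
\[
\ll X^{\delta/4}(X^{1-\delta/2}+K)\ll X.
\]
This completes the induction.

\section{Proof of Theorems \ref{thm:asymp} and \ref{thm:lower}}\label{sec:thmproof}
We may assume that $\epsilon\le1$, and we allow implied constants to depend on $\epsilon$. Take $K=N$. Let $c_n=\rho(n)^{1/2}a_n$ for odd squarefree $n$, and $c_\alpha=0$ otherwise. By \eqref{eqn:chin},
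\[
\sum_\alpha c_\alpha\chi_\alpha(m)=\sumstar_na_n\leg mn,\qquad
\|c\|^2=D,\qquad\|c\|_*^2=D_*.
\]
Put $M_0=2N^{1+\epsilon}$. Proposition \ref{prop:sieve} gives
\begin{equation}\label{eqn:upper}
S(M)\ll MD\qquad(M\ge M_0).
\end{equation}

\subsection{The smoothed sum}
Take $G=(2N)^{\epsilon/4}$. Then $\Delta_G(N)\ll1$ by Proposition \ref{prop:sieve}. For $M\ge M_0$ we have $GN\le M$ and $GN/M\ll M^{-3\epsilon/8}$. Proposition \ref{prop:key} with $\eta=\epsilon/32$ therefore gives
\[
\frac{\cS(M)}M-\frac2{3\pi}D=\int_{-\infty}^\infty\Phi(t)M^{it}\,dt+O(M^{-\epsilon/16}D).
\]
The two bounds in \eqref{eqn:Phibdd} imply that $\int|\Phi|^2\ll DD_*$. By Plancherel's theorem,
\begin{equation}\label{eqn:variance}
\int_{M_0}^\infty\left|\frac{\cS(M)}M-\frac2{3\pi}D\right|^2\frac{dM}M\ll DD_*.
\end{equation}

\subsection{Proof of Theorem \ref{thm:asymp}}
It remains to remove the weight, which we do by a Tauberian argument of Wiener's type. Put $u_0=\log M_0$ and
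\[
\mathcal E(u)=e^{-u}S(e^u)-\frac4{\pi^2}D,\qquad\kappa(v)=-e^{2v}W'(e^v).
\]
By \eqref{eqn:upper} and the monotonicity of $S$, we have $\mathcal E(u)\ll(1+e^{u_0-u})D$. The function $\kappa$ decays faster than any exponential, and
\begin{equation}\label{eqn:kappahat}
\int_{-\infty}^\infty\kappa(v)e^{itv}\,dv=(1+it)\xi(2+2it)\ne0.
\end{equation}
Write $(F\star\kappa)(u)=\int F(u+v)\kappa(v)\,dv$. Partial summation gives
\[
e^{-u}\cS(e^u)-\frac2{3\pi}D=(\mathcal E\star\kappa)(u).
\]

Let $\mathcal E_0=\mathcal E\,1_{[u_0,\infty)}$, so that $\mathcal E_0\ll D$. The decay of $\kappa$ shows that
\[
(\mathcal E_0\star\kappa)(u)=1_{u\ge u_0}(\mathcal E\star\kappa)(u)+O(e^{-|u-u_0|}D).
\]
Thus $\int|\mathcal E_0\star\kappa|^2\ll DD_*$ by \eqref{eqn:variance}.

Fix a non-negative Schwartz function $\phi$ with integral $1$ and compactly supported Fourier transform, and let $\phi_Y(v)=Y\phi(Yv)$. By \eqref{eqn:kappahat}, $\phi_Y$ is the convolution of $\kappa$ with a Schwartz function. Young's inequality then gives
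\begin{equation}\label{eqn:mollified}
\int_{-\infty}^\infty|\mathcal E_0\star\phi_Y|^2\ll_YDD_*.
\end{equation}

Since $S$ is non-decreasing, \eqref{eqn:upper} gives a constant $C_1=C_1(\epsilon)$ such that
\[
\mathcal E(u+v)\ge\mathcal E(u)-C_1vD\qquad(u\ge u_0,\ v\ge0).
\]
Put $h=\min(1,\delta/(2C_1))$, and let $u\ge u_0+1$. If $\mathcal E(u)>\delta D$, then $\mathcal E>\delta D/2$ on $[u,u+h]$. If $\mathcal E(u)<-\delta D$, then $\mathcal E<-\delta D/2$ on $[u-h,u]$. Choose $Y$ large in terms of $\epsilon$ and $\delta$. In either case $|\mathcal E_0\star\phi_Y|\ge\delta D/4$ on the middle third of the interval, so
\[
\int_{u-1}^{u+1}|\mathcal E_0\star\phi_Y|^2\gg_\delta D^2.
\]
By \eqref{eqn:mollified}, any $2$-separated set of such $u$ has $O_\delta(D_*/D)$ elements. Hence the corresponding values $M=e^u$ lie in $O_\delta(D_*/D)$ dyadic intervals. The range $N^{1+\epsilon}\le M\le eM_0$ meets $O(1)$ further intervals, and Theorem \ref{thm:asymp} follows.

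\subsection{Proof of Theorem \ref{thm:lower}}
The upper bound is \eqref{eqn:upper}. For the lower bound, apply Theorem \ref{thm:asymp} with $\delta=2/\pi^2$. Since $D_*\le2D$, there are at most $J=J(\epsilon)$ exceptional intervals. Let $C_\epsilon=2^{J+1}$ and $M\ge C_\epsilon N^{1+\epsilon}$. The numbers $M,M/2,\dots,M/2^J$ all exceed $N^{1+\epsilon}$ and lie in different dyadic intervals. So one of them, say $M'$, is not exceptional, and
\[
S(M)\ge S(M')\ge\frac2{\pi^2}\,2^{-J}MD.
\]
This proves Theorem \ref{thm:lower}.

\end{document}
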